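# The Picard groups of higher real K-theories for cyclic 2-groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Picard group of $E^{hG}$ for Morava $E$-theory at the prime 2, at every height and for every cyclic 2-subgroup $G$ of the stabilizer group. We also determine the exact period and the Gross–Hopkins dual of $E^{hG}$. The proof uses Ullman's regular slice filtration and does not require computing the homotopy fixed point spectral sequence.

## 1. The problem and the results

Let $E$ be the Morava $E$-theory of the height $h$ Honda formal group over $k=\mathbb F_{2^h}$. The stabilizer group $\mathbb S_h$ has a cyclic subgroup $G$ of order $2^n$, $n\ge1$, exactly when $h=2^{n-1}m$ for an integer $m$. The problem is to classify the invertible $E^{hG}$-modules.

**Best previous results.** These are quoted from memory, since I could not search the literature.

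* Heard–Li–Shi [HLS] treated $G=C_2$ at all heights. The Picard group is $\mathbb Z/2^{h+2}$, and the Gross–Hopkins dual is $\Sigma^{4+h}E^{hC_2}$.
* Beaudry–Bobkova–Hill–Stojanoska [BBHS] found $\mathbb Z/32\oplus\mathbb Z/2$ for $G=C_4$ and $h=2$.
* Duan–Hill–Li–Liu–Shi–Wang–Xu [D+] proved that $E^{hG}$ is $2^{h+n+1}$-periodic. To my knowledge, minimality was known only in computed cases.

Those Picard computations, like the odd-primary ones of [HMS], use a known homotopy fixed point spectral sequence. For $n\ge2$ this is available only in a few low-height cases.

**Theorem A.** For every $h$ and every cyclic $G\subset\mathbb S_h$ of order $2^n$, $n\geq 1$,
$$\operatorname{Pic}(E^{hG})\cong \mathbb Z/2^{h+n+1}\ \oplus\ \bigoplus_{j=1}^{n-1}\mathbb Z/2^{\,h/2^j}.$$
The first summand is generated by $\Sigma E^{hG}$, so the exact period is $2^{h+n+1}$. Every invertible module is $(S^V\wedge E)^{hG}$ for some $V\in RO(G)$.

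**Theorem B.** Let $IE=F(M_hE,I_{\mathbb Q/\mathbb Z})$ be the Gross–Hopkins dual of $E$. Let $\lambda$ be a faithful rotation representation of $G$ on $\mathbb R^2$, and put $U=m\,\mathbb R[G/C_2]$. As $E$-modules with $G$-action,
$$IE\simeq S^{2-\lambda+U}\wedge E.$$

To my knowledge both theorems are new for $n\ge 2$ and $h>2$. For example, the Hill–Hopkins–Ravenel case $h=4$, $G=C_8$ has Picard group $\mathbb Z/256\oplus\mathbb Z/4\oplus\mathbb Z/2$. Section 8 extends the computation to all even-order finite subgroups of $\mathbb S_h$ when $h\not\equiv2\pmod4$. Groups containing $Q_8$ are not treated.

**Method.** Ullman's key idea [U] is that the *regular* slice filtration is multiplicative and is governed by rescaled connectivity of geometric fixed points. We apply it to an unknown invertible module and descend one index-two subgroup at a time. At each step the obstructions lie in a Tate spectral sequence whose differentials can all be determined.

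Several ideas are borrowed. Localizations and Tate constructions of slice towers were studied by Meier–Shi–Zeng and Liu–Shi–Yan. The quadratic equation in §5 is an analogue of the Mathew–Stojanoska formula for Picard differentials. Theorem B is modelled on the $C_2$-dualities of Hill–Meier and Greenlees–Meier. Section 7 was suggested by Bredon's use of the product $x\cdot Tx$ for an involution $T$.

## 2. Preliminaries

Let $\gamma$ generate $G$. Write $H'$ for the index-two subgroup of $H$, and put $Q=G/G'$. Let $\sigma$ and $\rho$ be the sign and regular representations of $G$. Put $\kappa=2^{n-1}$, $\nu_i=2^i-1$ and $W=W(k)$. Write $E_t=\pi_tE$, and let $\mathfrak m\subset E_0$ be the maximal ideal.

We regard $E$ as a cofree genuine $G$-spectrum. For $H\neq1$ put
$$T^HX=(X^{H'})^{t(H/H')}=\Phi^HF(E\mathcal P_+,X),$$
where $\mathcal P$ is the family of proper subgroups of $H$. The functors $\Phi^H$ and $T^H$ are lax symmetric monoidal. They kill spectra induced from proper subgroups and turn $S^V\wedge-$ into $S^{V^H}\wedge-$. The functor $T^H$ inverts $H'$-equivalences. The map $X^H\to (X^{H'})^{h(H/H')}$ is a pullback of $\Phi^HX\to T^HX$.

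We use the following published results.

**(F1) Descent** [HMS]. The extension $E^{hG}\to E$ is faithful Galois. Thus $\Pi_G:=\operatorname{Pic}(E^{hG})$ is the group of invertible $E$-modules with semilinear $G$-action. Also $\operatorname{Pic}(E)=\mathbb Z/2$, generated by $\Sigma E$ (Baker–Richter). We write $[V]$ for the class of $S^V\wedge E$.

**(F2) Regular slices** [U], [HY]. Write $P_tX$ for the regular slice $t$-connective cover, and $\mathrm{gr}_tX=P_tX/P_{t+1}X$. The tower is multiplicative and commutes with restriction. Smashing with $S^\rho$ shifts it by $|G|$. The covers $P_0$ and $P_1$ are the Postnikov covers. A spectrum $X$ is $\ge t$ if and only if every $\Phi^HX$ is $\lceil t/|H|\rceil$-connective. If $X$ is concentrated over $G$, then $P_tX$ is its $\lceil t/|G|\rceil$-connective cover.

**(F3) Real orientations** [HS]. The $C_2$-spectrum $E$ is Real oriented, and $\pi^{C_2}_{j\rho_{C_2}}E\to E_{2j}$ is onto.

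We make the orientation 2-typical using the Real Quillen idempotent. Its norm is an equivariant homotopy ring map $\varphi:MU^{((G))}\to E$, where the source is localized at 2. Fix a unit $u\in E_2$ and a lift $\bar u$. The norm $N_{C_2}^G\bar u\in\pi^G_\rho E$ is a unit, so $[\rho]=0$.

**(F4) Slice and slice differentials theorems** [HHR, §5, Theorems 6.1 and 9.9]. The slices of $MU^{((G))}$ are sums of spectra $H\underline{\mathbb Z}_{(2)}\wedge G_+\wedge_HS^{d\rho_H}$ with $H\ne1$, and the zero slice is $H\underline{\mathbb Z}_{(2)}$. Its slice and regular slice towers therefore agree [U].

There are classes $\bar r_j\in\pi^{C_2}_{j\rho_{C_2}}MU^{((G))}$ whose underlying classes give the strict isomorphism $x+\sum r_jx^{j+1}$ from the formal group law $F$ to the 2-typification of $\gamma_*F$. In the spectral sequence of $\Phi^GP_\bullet MU^{((G))}$, let $b$ generate $\pi_2\Phi^GH\underline{\mathbb Z}$. Then $b^{2^{i-1}}$ survives until it hits the class of $N_{C_2}^G\bar r_{\nu_i}$.

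**(F5) Tate orbit lemma** [NS, Lemma II.4.1]. If $X$ is a bounded below spectrum with $C_4$-action, then $X^{tC_4}\simeq(X^{tC_2})^{h(C_4/C_2)}$.

**Lemma 2.1.** If $X$ is cofree and $H\ne1$, then $\Phi^HP_tX\to T^HP_tX$ is the $\lceil t/|H|\rceil$-connective cover.

*Proof.* Restrict to $H$. Put $c=\lceil t/|H|\rceil$ and $X_1=F(E\mathcal P_+,P_tX)$. Let $X_2$ be the fiber of the map from $X_1$ to the spectrum concentrated over $H$ with fixed points $\tau_{<c}\Phi^HX_1$. By (F2), $X_2\ge t$ and $X_1/X_2<t$. Since $X$ is cofree, $X/X_1=F(E\mathcal P_+,X/P_tX)$, which is also $<t$. Hence $X_2=P_tX$, and the claim follows. ∎

For a $G$-module $D$, define the **standard slice**
$$\mathcal S_t(D)=P_tF(EG_+,\Sigma^tHD).$$

**Lemma 2.2.** Suppose the underlying spectrum of $X$ is $\Sigma^tHD$. Then $X\simeq \mathcal S_t(D)$ if and only if $\Phi^HX\to T^HX$ is the $\lceil t/|H|\rceil$-connective cover for every $H\ne1$. Moreover:

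1. $\mathcal S_0(D)=H\underline D$, where $\underline D$ is the fixed point Mackey functor.
2. $\underline\pi_{-1}\mathcal S_t(D)=0$ for $t\le-2$.
3. $\mathcal S_t$ and $T^H\mathcal S_t$ commute with sums and filtered colimits.
4. $H\underline{\mathbb Z}\wedge G_+\wedge_HS^{d\rho_H}$ is standard.

*Proof.* Necessity is Lemma 2.1. Conversely, the condition gives $X\ge t$, and hence a map $X\to\mathcal S_t(D)$. By induction on $H$, this map is an equivalence on $T^H$ and then on $\Phi^H$.

Part 1 is immediate. For part 2, the cofiber of $\mathcal S_t(D)\to F(EG_+,\Sigma^tHD)$ has $\underline\pi_0=0$, and the target has $\underline\pi_{-1}=0$.

For part 3, standard $t$-slices have no homotopy above degree $\max(t,0)$. Tate constructions commute with filtered colimits that are uniformly bounded above, so these colimits preserve the criterion.

Part 4 follows from part 1, the criterion and the double coset formula. ∎

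## 3. The action on coefficients

Put $t_i=\varphi(r_{\nu_i})$, and define elements of $E_0$ by
$$y_i=t_i/u^{\nu_i}\quad(i<m),\qquad y_m=\gamma u/u-1 .$$
For $a\in E_0$ put $N(a)=\prod_{j<\kappa}\gamma^ja$. The involution $\gamma^\kappa$ fixes $E_0$ and negates $u$, so
$$N(1+y_m)=-1.\tag{3.1}$$
The next lemma is a variant of the description of $E_*$ in [BHSZ].

**Lemma 3.1.** The element $t_m$ is a unit. The $h$ elements $\gamma^jy_i$, for $1\le i\le m$ and $0\le j<\kappa$, form a regular system of parameters of $E_0$.

*Proof.* Let $C$ be an equivariant graded quotient ring of $E_*$ on which $G$ acts trivially. Then $2=0$ in $C$. The strict isomorphism $\psi:F\to\gamma_*F$ becomes an automorphism over $C$, and its $\kappa$-fold composite is $[-1]_F$. Thus $\mathbb Z[\zeta]$ acts on $F$ over $C$, where $\zeta$ is a primitive $2^n$-th root of unity.

By 2-typicality, $\psi$ has the form $x+_F\sum^F t'_jx^{2^j}$. If $t_1,\dots,t_{i-1}$ vanish in $C$, it follows that $[\zeta-1](x)=t_ix^{2^i}+\cdots$. Since $2$ is a unit times $(\zeta-1)^\kappa$, we get
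$$[2](x)=(\text{a positive power of }t_i)\,x^{2^{i\kappa}}+\cdots .$$
Taking $C=k[u^{\pm1}]$, where the height is $m\kappa$, shows that $y_i\in\mathfrak m$ and that $t_m$ is a unit.

Let $J\subset \mathfrak m$ be generated by all $\gamma^jy_i$, and take $C=E_*/(J,\ a-\gamma a:a\in E_0)$. The displayed formula shows that $2,v_1,\dots,v_{h-1}$ vanish in $C$, so $C_0=k$. Hence $1-\gamma$ is surjective on $\mathfrak m/(J+\mathfrak m^2)$. It is also nilpotent there, so this space is zero. By Nakayama's lemma $J=\mathfrak m$. Finally, $\dim E_0=h$. ∎

**Lemma 3.2.** $T^G\mathcal S_t(E_t)=0$ unless $|G|$ divides $t$.

*Proof.* Consider the graded Laurent polynomial ring
$$A=W[\gamma^jt_i,\ (\gamma^ju)^{\pm1}: i<m,\ j<\kappa],$$
on which $G$ permutes monomials up to sign. Its degree zero part is smooth over $W$ of relative dimension $h-1$. By Lemma 3.1, $E_0$ is the completion of $A_0$ at a $G$-stable maximal ideal.

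The ring $A_0$ is finite over the Noetherian ring $A_0^G$, so $E_t=A_t\otimes_{A_0^G}\widehat{A_0^G}$. The completion is flat. By Lazard's theorem, the $G$-module $E_t$ is therefore a filtered colimit of finite sums of copies of $A_t$.

An orbit of monomials in $A_t$ with stabilizer $H$ spans the module $H_t(G_+\wedge_HS^{d\rho_H};W)$, where $d|H|=t$. If $|G|\nmid t$, then $H$ is proper. Now apply Lemma 2.2(3) and (4). ∎

**Lemma 3.3.** Put $B=E_0^{G'}$ and $g_i=N(y_i)$.

1. $\hat H^*(Q;B)=R_0[b^{\pm1}]$, where $b\in \hat H^{-2}$ and $R_0=k[[g_1,\dots,g_{m-1}]]$. The map $N:E_0\to R_0$ is onto.
2. Every free rank-one $B$-module with semilinear $Q$-action has a generator $z$ with $\gamma z=\pm z$.

*Proof.* Filter $B$ by $B\cap\mathfrak m^j$. Orbit sums of monomials lift to invariants, so $\operatorname{gr}B=k[\gamma^jy_i]^{G'}$. This is the direct sum of $k[g_1,\dots,g_m]$ and a free $k[Q]$-module. We obtain a multiplicative spectral sequence
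$$k[g_1,\dots,g_m][\beta^{\pm1}]\Longrightarrow\hat H^*(Q;B),\qquad \beta\in\hat H^{-1},\quad \beta^2=b.$$
It converges because $B$ is profinite. The constants, the $g_i$ and $b$ are permanent cycles.

Expanding (3.1) gives $g_m=(1+\gamma)a$ for some $a\in B$ with $a\equiv1 \pmod{\mathfrak m}$. Thus the first differential is $d\beta=g_m$. The next page is $k[g_1,\dots,g_{m-1}][b^{\pm1}]$, which is even, so the sequence collapses.

The map $N:E_0\to R_0$ is a continuous ring homomorphism, because its cross terms are transfers. Its image is compact and contains $k$ and the $g_i$. This proves part 1.

For part 2, the corresponding spectral sequence of the module starts out free of rank one, on a class $z$. Its first possible differential has the form $dz=a\beta^{-1}z$ with $a\in k[g_1,\dots,g_m]$. The equation $d^2z=0$ gives $a(a+g_m)=0$. So either $z$ or $\beta z$ is a cycle. The next page lies in a single parity, so that cycle lifts to a Tate cocycle. The lift is an invariant or anti-invariant generator. ∎

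## 4. The slice tower of $E$

Define filtered commutative ring spectra
$$Y_c=\Phi^GP_{c|G|}E,\qquad \hat Y_c=T^GP_{c|G|}E.$$
Write $\tau$ for the structure maps, which lower filtration by one. We bigrade by (degree, filtration). The differential $d_r$ lowers degree by one and raises filtration by $r$.

Let $v$, of bidegree $(1,1)$, be the class of $N_{C_2}^G\bar u$. Put $R=R_0[v^{\pm1}]$. Let $f_i\in R_{\nu_i}$ be the class of $\varphi(N_{C_2}^G\bar r_{\nu_i})$.

**Theorem 4.1.** All slices of $E$ are standard. Furthermore:

1. $\pi_*\operatorname{gr}Y=R[b]$ and $\pi_*\operatorname{gr}\hat Y=R[b^{\pm1}]$, with $b$ in bidegree $(2,0)$. Also $\pi_cY_c=R_c$.
2. $f_i=g_iv^{\nu_i}$ for $i<m$, and $f_m$ is a unit.
3. The class $b^{2^{i-1}}$ lifts to some $\zeta_i\in\pi_{2^i}(Y_0/Y_{\nu_i})$ with boundary $f_i$.
4. For $i\le m$, the spectral sequence of $\hat Y$ satisfies
$$\mathcal E^r=R/(f_1,\dots,f_{i-1})\,[b^{\pm2^{i-1}}]\quad(\nu_{i-1}<r\le\nu_i),\qquad d_{\nu_i}b^{2^{i-1}}=f_i .$$
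5. $\tau^{\nu_m}=0$ in the bigraded homotopy rings of $Y$ and $\hat Y$.

*Proof.* The slices are standard for the trivial group. Assume inductively that they are standard for $G'$.

Then $\mathrm{gr}_tE\to\mathcal S_t(E_t)$ is a $G'$-equivalence, so $T^G$ inverts it. Lemmas 3.2 and 3.3, together with $\rho$-periodicity, give $\pi_*\operatorname{gr}\hat Y=R[b^{\pm1}]$. The image in $R$ of a class in $\pi^G_{*\rho}E$ is determined by its underlying class, which gives part 2.

By Lemma 3.3(1) and (F3), every element of $R_0$ is represented by a norm in $\pi_0^GE$. Hence $R$ consists of permanent cycles.

Part 3 is the image of (F4) under $\varphi$. Part 4 follows from the Leibniz rule, since each $f_i$ is a nonzerodivisor modulo its predecessors. The class $\varphi(N_{C_2}^G\bar r_{\nu_m})$ is a unit, because $t_m$ is a unit and $E$ is cofree. By part 3, its class in $Y$ is killed by $\tau^{\nu_m}$. This proves part 5.

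Next we show that $\pi_{-1}\hat Y_0=0$. By part 5, a nonzero element would have a maximal filtration $s\ge0$. It would be detected by a permanent cycle $a\,b^{-(s+1)/2}$ that is not hit by any $d_r$ with $r\le s$. Since $\mathcal E^{\nu_m+1}=0$, this class is nonzero on some page $\nu_i>s$ and is hit there. Part 4 then forces $2^i\mid s+1$. This contradicts $0<s+1\le 2^i-1$.

By periodicity, $\pi_0\hat Y_1=0$ as well. Moreover $\pi_0\hat Y_0\to R_0$ is onto. The long exact sequence therefore gives a cofiber sequence
$$\tau_{\ge1}\hat Y_1\to\tau_{\ge0}\hat Y_0\to\tau_{\ge0}\operatorname{gr}_0\hat Y.$$
By Lemma 2.1, this says that $\Phi^G\mathrm{gr}_0E=\tau_{\ge0}T^G\mathrm{gr}_0E$. Periodicity handles all $t$ divisible by $|G|$.

For other $t$, we have $\lceil t/|G|\rceil=\lceil (t+1)/|G|\rceil$ and $T^G\mathrm{gr}_tE=0$. So $\Phi^G\mathrm{gr}_tE=0$ by Lemma 2.1.

Lemma 2.2 now shows that all slices are standard. The rest of part 1 follows, since $Y_c$ is $c$-connective. ∎

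Part 5 gives $\Phi^HE=0$ for all $H\neq1$. Thus $\Phi^H$ and $T^H$ vanish on every genuine $E$-module $X$, and
$$X_{hH}\simeq X^H\simeq X^{hH}.\tag{4.1}$$

## 5. The order of the Picard group

**Theorem 5.1.** The kernel of $\Pi_G\to\Pi_{G'}$ is cyclic of order $2^{m+1}$, generated by $\theta=[1-\sigma]$.

*Proof.* Let $L$ lie in the kernel. Then $\pi_0^{G'}L$ is free of rank one over $B$. By Lemma 3.3(2), after possibly twisting by $\theta$, it has an invariant generator $z$. Put $X=(P_0L)^{G'}$, a connective spectrum with $Q$-action.

We first establish a criterion.

> $(*)$ The module $S^{2j(\sigma-1)}\wedge L$ is trivial if and only if the image of $\pi_{2j}X^{tQ}\to R_0b^jz$ contains a generator.

A trivialization gives a homotopy fixed point of $S^{2j(\sigma-1)}\wedge X$, and hence such a Tate class. Conversely, the homotopy orbits of this spectrum are connective, so any such Tate class lifts to a homotopy fixed point. Its underlying element is $cz$, where $c\in E_0^G$ maps to a unit of $R_0$. So $c$ is a unit, and the fixed point trivializes the module. This proves $(*)$.

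The spectral sequence of $T^GP_{\bullet|G|}L$ is a module over $\mathcal E^r$. Multiplication by $z$ gives an equivalence $(\operatorname{gr}E)^{G'}\to(\operatorname{gr}L)^{G'}$ of spectra with $Q$-action. So its first page is free on $z$.

Suppose that page $r$ is free on $z'=b^jz$, with $\nu_{i-1}<r\le\nu_i$. For degree reasons, $d_rz'=0$ if $r$ is even, and otherwise
$$d_rz'=a\,b^{-(r+1)/2}z',\qquad a\in R/(f_1,\dots,f_{i-1}).$$
By Theorem 4.1(4), this vanishes unless $2^i\mid r+1$, that is, unless $r=\nu_i$. In that case
$$0=d_r^2z'=a(a+f_i)\,b^{-2^i}z'.$$
The ring $R/(f_1,\dots,f_{i-1})$ is a domain, so $a=0$ or $a=f_i$. Accordingly $z'$ or $b^{2^{i-1}}z'$ is a cycle, and it freely generates the next page.

By induction, some $b^jz$ is a cycle for all $d_r$ with $r\le\nu_m$. Its boundary is then divisible by $\tau^{\nu_m}=0$, so it lifts to $\pi_{2j}X^{tQ}$. By $(*)$, $L$ is a multiple of $\theta$.

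It remains to find the order of $\theta$. If an odd multiple vanished, there would be a unit $c\in B$ with $\gamma c=-c$. This is impossible, since $\hat H^{-1}(Q;B)=0$ and $(1-\gamma)B\subset\mathfrak m$. By $(*)$ and Theorem 4.1(4), $2j\theta=0$ exactly when $2^m\mid j$. ∎

**Corollary 5.2.** The map $RO(G)\to\Pi_G$ is onto, and
$$\log_2|\Pi_G|=n+1+\sum_{j=0}^{n-1}h/2^j .$$

*Proof.* The group $RO(G')$ is generated by $\rho_{G'}$ and restrictions from $G$, and $[\rho_{G'}]=0$. By induction, $RO(G)\to\Pi_{G'}$ is therefore onto. Apply Theorem 5.1, starting from $\operatorname{Pic}(E)=\mathbb Z/2$. ∎

## 6. Local cohomology and duality

Choose $z_1,\dots,z_h\in E_0^G=\pi_0^GP_0E$ generating an $\mathfrak m$-primary ideal of $E_0$. For instance, take the elementary symmetric functions of the $\gamma^jy_i$. On $P_0E$-modules put
$$\Gamma_zX=\operatorname{fib}(X\to X[z^{-1}]),\qquad \Gamma=\Gamma_{z_1}\cdots\Gamma_{z_h}.$$
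Then $\Gamma E$ is the monochromatic layer $M_hE$. Define
$$L=S^U\wedge\Gamma E,\qquad L_t=S^U\wedge\Gamma P_tE .$$
We have $\dim U=h$. For $H\ne1$ we have $\dim U^H=m_H$, where $m_H=2h/|H|$. The underlying homotopy of $L$ is even, and
$$D:=\pi_0L=H^h_{\mathfrak m}(E_0)\otimes\det U .$$

**Proposition 6.1.** We have $L_t=P_tL$, and all slices of $L$ are standard. In particular $\underline\pi_0L=\underline D$ and $\underline\pi_{-1}L=0$.

*Proof.* The underlying homotopy of $L_t/L_{t+1}$ lies in degree $t$.

Fix $H\neq 1$, and let $R_{0,H}$ be the ring $R_0$ for the group $H$. It is regular local of dimension $m_H-1$, and the $z_i$ generate an ideal primary to its maximal ideal. So its local cohomology is a single module $D_H$, in degree $m_H-1$.

Both $\Phi^H$ and $T^H$ commute with $\Gamma$ on the bounded spectrum $\mathrm{gr}_tE$. They vanish on $L_t/L_{t+1}$ unless $t=c|H|$ for some $c$. In that case Theorem 4.1 identifies their comparison map on homotopy with
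$$\Sigma^{c+1}D_H[b]\longrightarrow\Sigma^{c+1}D_H[b^{\pm1}].$$
This is the $c$-connective cover. So $L_t/L_{t+1}$ is standard by Lemma 2.2.

The connectivity of each $\Phi^HL_t$ tends to infinity with $t$, so $L_t\ge t$. Also $L/L_t$ is a filtered colimit of finite extensions of slices of dimension $<t$. Hence $L_t=P_tL$. The last assertion follows from Lemma 2.2(1) and (2), since the $(-1)$-slice is zero. ∎

**Lemma 6.2.** There is a $G$-invariant homomorphism $\ell:D\to\mathbb Q/\mathbb Z$ that generates the dual of $D$ over $E_0$. In particular $\ell$ is nonzero on the socle of $D$.

*Proof.* By Lemma 3.1, the module of continuous differentials of $E_0$ over $W$ has basis
$$d(\gamma^jy_i)\quad(i<m,\ j<\kappa),\qquad d\log\gamma^j(1+y_m)\quad(j<\kappa-1).$$
By (3.1), these span a $G$-stable lattice in the representation $U-1$. Therefore $\Omega^{h-1}\cong E_0\otimes\det U$ equivariantly.

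Local duality provides the canonical residue $H^h_{\mathfrak m}(\Omega^{h-1})\to W[1/2]/W$, which is invariant under $W$-automorphisms. Compose it with the trace to $\mathbb Q_2/\mathbb Z_2$. ∎

**Proof of Theorem B.** Use the cofiber sequence $S(\lambda)_+\to S^0\to S^\lambda$. Since $\pi^G_{-1}L=0$, the group $\pi^G_{-1}F(S(\lambda)_+,L)$ injects into $\pi^G_{\lambda-2}L$. The circle $S(\lambda)$ has one free 0-cell and one free 1-cell, so the former group contains $D/(1-\gamma)D$.

Thus the transfer induces an injection
$$D/(1-\gamma)D\hookrightarrow\pi^G_{\lambda-2}L=\pi_0(S^{2-\lambda}\wedge L)_{hG},$$
where the equality is (4.1). Extend $\ell$ over the larger group, using that $\mathbb Q/\mathbb Z$ is injective. The extension is a homotopy fixed point of $S^{\lambda-2-U}\wedge IE$ whose underlying class is a free generator. It defines the required equivalence. ∎

## 7. The extension problem

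The next theorem determines how the kernels in Theorem 5.1 fit together.

**Theorem 7.1.** Let $n\ge2$ and $q=2m$. Let $\lambda'$ be the rotation representation with kernel $G''=(G')'$, and put $V=2^q(1+\sigma-\lambda')$. Then $[V]\ne0$.

*Proof.* In this proof, $Y,\hat Y,R,f_i,g_i,b,\zeta_i$ denote the objects of §4 **for the group $G'$**, so that $q$ replaces $m$. The towers $Y$, $\hat Y$ and $Z=\Gamma Y$ carry residual $Q$-actions. We work with spectra with $Q$-action and their homotopy fixed points.

After forgetting the action, $Z=\Gamma_{g_1}\cdots\Gamma_{g_{q-1}}Y$. Hence
$$\pi_*\operatorname{gr}Z=\Sigma^{1-q}H^{q-1}_{(g_1,\dots,g_{q-1})}(R)[b].$$
Call an element a *socle element* if the maximal ideal of $R_0$ kills it.

**Step 1: a nonequivariant class.** For $i<q$, the class
$$\zeta_i/f_i\in\pi_1(Y_{-\nu_i}/Y_0)[g_i^{-1}]$$
has boundary $1$. So the pair $(1,\zeta_i/f_i)$ lifts to $\pi_0\operatorname{fib}(Y_0\to Y_{-\nu_i}[g_i^{-1}])$.

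Let $\chi_i\in\pi_0\Gamma_{g_i}Y_{-\nu_i}$ be the image of such a lift. It maps to $\tau^{\nu_i}$ in $Y$. In the associated graded it is the local cohomology class $b^{2^{i-1}}/f_i$.

Put $a=\sum_{i<q}\nu_i=2^q-q-1$. The product $\chi=\chi_1\cdots\chi_{q-1}\in\pi_0Z_{-a}$ maps to $\tau^a$ in $Y$. In $\operatorname{gr}Z$ it is the nonzero socle element
$$b^{2^{q-1}-1}/(f_1\cdots f_{q-1}).$$

**Step 2: its norm.** The map $Z_{-2a}\to Y_{-2a}$ is terminal among maps from torsion $Y_0$-modules. So the multiplication $Z_{-a}\wedge_{Y_0}Z_{-a}\to Y_{-2a}$ lifts to $Z_{-2a}$ through a contractible space of choices. The lift is therefore $Q\times\Sigma_2$-equivariant.

Restrict to the diagonal subgroup of $Q\times\Sigma_2$ and precompose with the norm of $\chi$. This gives a $Q$-map $N\chi:S^0\to Z_{-2a}$. Its underlying class is $\chi\cdot\gamma\chi=\tau^a\chi$.

Let $w:S^{1+\sigma}\to Y_2$ be the equivariant unit $\Phi^{G'}(N_{C_2}^G\bar u)$, and put $p=2^q-m-1$. We get a $Q$-map
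$$\omega=\tau^{q-1}w^p\,N\chi:\ S^{p(1+\sigma)}\longrightarrow Z_1$$
with underlying class $\tau^{2^q-2}w^p\chi$.

Let $\partial$ denote the boundary map from $\operatorname{gr}_0$ to filtration one. Theorem 4.1(3) gives $\partial(b^{2^{q-1}})=\tau^{2^q-2}f_q$. Multiply this by $f_q^{-1}w^p\chi$, which has filtration zero. We conclude that the underlying class of $\omega$ is $\partial\alpha$, for a nonzero socle element $\alpha\in\pi_*\operatorname{gr}_0Z$.

**Step 3: using the supposed periodicity.** Suppose $[V]=0$, and choose a unit $S^V\to E$. All fixed point dimensions of $V$ are nonnegative, so this map lifts to $P_0E$. Applying $\Phi^{G'}$ gives a $Q$-map
$$e:S^{2^q(1+\sigma)}\to Y_0 .$$
Since $V$ restricts to zero on $G''$, the map $S^V\wedge P_0E\to P_0E$ is a $G''$-equivalence. So $e$ is a unit in $\hat Y_0$.

Write $T=T^{G'}$. We have $\Phi^{G'}L_{c|G'|}=S^{m(1+\sigma)}\wedge Z_c$. Suspend $\omega$ and $\alpha$ accordingly, map them to the Tate construction, and multiply by $e^{-1}$. This gives a $Q$-map
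$$\omega':S^{-1-\sigma}\to TL_1$$
with underlying class $\partial\alpha'$. By the proof of Proposition 6.1, $\alpha'$ is a nonzero socle element of
$$\pi_{-1}T(\mathrm{gr}_0L)=H^1(G'/G'';D^{G''})\cong D_{G'}.$$

For any spectrum $X$ with $Q$-action, the cofiber sequence $Q_+\to S^0\to S^\sigma$ shows that the composite
$$\pi_{-1}(S^\sigma\wedge X)^{hQ}\xrightarrow{\ \mathrm{res}\ }\pi_{-2}X\xrightarrow{\ \mathrm{tr}\ }\pi_{-2}X^{hQ}$$
is zero. Thus $\partial\operatorname{tr}(\alpha')=\operatorname{tr}(\partial\alpha')=0$. So $\operatorname{tr}(\alpha')$ lifts to $\pi_{-1}(TL_0)^{hQ}$.

Write $C_4=G/G''$. By (F5) and connectivity of homotopy orbits,
$$\pi_{-1}(TL_0)^{hQ}\cong\pi_{-1}(\tau_{\ge0}L^{G''})^{hC_4}.$$
Since $\pi_0(\tau_{<0}L^{G''})^{hC_4}=0$, this group injects into $\pi_{-1}(L^{G''})^{hC_4}=\pi_{-1}^GL$. That group is zero by Proposition 6.1. Therefore $\operatorname{tr}(\alpha')=0$.

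**Step 4: the transfer is nonzero.** By (F5), the transfer in question is the corestriction
$$\operatorname{cor}:H^1(C_2;D^{G''})\to H^1(C_4;D^{G''}),$$
where $C_2=G'/G''$. The socle of the source is one-dimensional over $k$. It contains the image of $H^1(C_2;\operatorname{soc}D)$.

The group $G$ acts trivially on $\operatorname{soc}D\cong k$. By Lemma 6.2, $\ell$ therefore maps $H^1(C_2;\operatorname{soc}D)$ nontrivially to $H^1(C_2;\mathbb Q/\mathbb Z)$. Corestriction
$$H^1(C_2;\mathbb Q/\mathbb Z)\to H^1(C_4;\mathbb Q/\mathbb Z)$$
is injective, because it is dual to the surjection $C_4\to C_2$, $g\mapsto g^2$.

Since $\ell$ is invariant, it commutes with corestriction. So $\operatorname{cor}$ is nonzero on the socle. It is $W$-linear, hence injective on the socle. Thus $\operatorname{tr}(\alpha')\ne0$, contradicting Step 3. ∎

## 8. Proof of Theorem A

Put $s=[1]$. For $n=1$, the relation $[\rho]=0$ gives $\theta=2s$, and Corollary 5.2 finishes the proof. Assume now that $n\ge2$.

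For $0\le j\le n-1$, let $\lambda_j$ be a rotation representation with kernel of order $2^j$, so that $\lambda_{n-1}=2\sigma$. The class $[\lambda_j]$ is independent of this choice, because odd power maps between representation spheres are 2-local equivalences. Put
$$a_j=h/2^j,\qquad x_j=[2-\lambda_j],\qquad \xi_j=2^{a_j-1}x_j.$$
By Theorem 5.1, $\xi_{n-1}=2^m\theta$ is the unique element of order two in the kernel of restriction to $G'$.

**Lemma 8.1.** For $0\le j\le n-2$ there are odd integers $c_j$, with $c_{n-2}=1$, such that $2\xi_j=c_j\xi_{j+1}$.

*Proof.* Tensor induction is a homomorphism $\mathcal N:\Pi_{G'}\to\Pi_G$ with $\mathcal N[V_0]=[\operatorname{Ind}V_0]$ for $V_0\in RO(G')$.

The class $[V]$ of Theorem 7.1 is $\mathcal N$ of the order-two element $2^{2m}[1-\sigma_{G'}]$. It restricts to twice that element, which is zero. Since $[V]\ne0$, we get $[V]=\xi_{n-1}$. On the other hand, $[V]=2^{2m}(x_{n-2}-\theta)=2\xi_{n-2}$. This proves the case $j=n-2$.

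For $j<n-2$, use induction on $n$ and descending induction on $j$. There is an odd $c$ such that $\delta=2\xi_j-c\xi_{j+1}$ restricts to zero. For $i\le n-2$,
$$\mathcal N(\operatorname{res}x_i)=[(1+\sigma)(2-\lambda_i)]=2x_i-2\theta.$$
Since $a_{j+1}\ge 2m\geq m+1$, it follows that $0=\mathcal N(\operatorname{res}\delta)=2\delta$. Hence $\delta$ is $0$ or $\xi_{n-1}$. Both are even multiples of $\xi_{j+1}$, which proves the claim. ∎

The values of the $c_j$ will not affect the isomorphism type. Regard $\Pi_G$ as a $\mathbb Z_{(2)}$-module, and set
$$e_0=x_0,\qquad e_j=x_j-c_{j-1}^{-1}2^{a_j+1}x_{j-1}\quad(1\le j\le n-2),\qquad e_{n-1}=\theta-2^mx_{n-2}.$$
These elements and $s$ generate $\Pi_G$. Lemma 8.1 gives
$$2^{h+n-1}e_0=0,\qquad 2^{a_j-1}e_j=0\quad(1\le j\le n-2),\qquad 2^{a_{n-1}}e_{n-1}=0.$$
The relation $[\rho]=0$ reads
$$2^ns=\theta+\sum_{j=0}^{n-2}2^{n-2-j}x_j=e_{n-1}+\sum_{j=0}^{n-2}\epsilon_j2^{n-2-j}e_j.$$
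The $\epsilon_j$ are units, because substituting from the top down changes the coefficient of $x_j$ only by multiples of $2^{n-1-j}$.

Define $p_0=\epsilon_0e_0-4s$, and $p_j=\epsilon_je_j+2p_{j-1}$ for $1\le j\le n-2$. Then $p_{n-2}=-e_{n-1}$. So $s,p_0,\dots,p_{n-2}$ generate $\Pi_G$, and $2^{a_{n-1}}p_{n-2}=0$.

If $j\ge1$ and $2^{a_{j+1}}p_j=0$, then
$$2^{a_j}p_{j-1}=2^{a_j-1}(p_j-\epsilon_je_j)=0,$$
because $a_j-1\ge a_{j+1}$. Thus $2^{a_{j+1}}p_j=0$ for all $j$. Finally,
$$2^{h+n+1}s=2^{h+n-1}(\epsilon_0e_0-p_0)=0.$$
We obtain a surjection
$$\mathbb Z/2^{h+n+1}\oplus\bigoplus_{j=1}^{n-1}\mathbb Z/2^{a_j}\longrightarrow\Pi_G$$
that sends the first generator to $s$. By Corollary 5.2 the two groups have the same order, so it is an isomorphism. ∎

**Corollary 8.2.** If a finite subgroup $K\subset\mathbb S_h$ has a nontrivial cyclic Sylow 2-subgroup $G$, then
$$\operatorname{Pic}(E^{hK})\cong\operatorname{Pic}(E^{hG})\oplus\mathbb Z/[K:G].$$
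By Hewett's classification [He], this covers every finite subgroup of even order when $h\not\equiv2\pmod4$.

*Proof.* The kernel of $\mathbb S_h\to k^\times$ is pro-2, and $\operatorname{Aut}(G)$ is a 2-group. So $K=G\times C$, where $C$ embeds in $k^\times$.

The restriction $\Pi_K\to\Pi_G$ is onto, because representations of $G$ extend to $K$. Since $|C|$ is odd and $E^{hG}$ is 2-local, descent along $C$ identifies its kernel with
$$H^1(C;(E_0^G)^\times)=\operatorname{Hom}(C,k^\times)\cong\mathbb Z/|C|.$$
The extension splits because the orders are coprime. ∎
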